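\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\calS{\mathcal{S}}
\def\calB{\mathcal{B}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}

\title{The period of balanced assignments of periodic tasks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper considers weekly tasks shared by $q$ workers, under arbitrary constraints on the weekly schedules. An assignment is {\em balanced} if, in the long run, each worker gets a fraction $1/q$ of the occurrences of each task. Gachet and Meunier proved that, when balanced assignments exist, one of them has period at most $q^2q!$, and asked whether this is tight. It is shown that a period $q^{O(\log q)}$ always suffices, and that a period $q^{(\log q)^{1-o(1)}}$ is sometimes necessary.

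The proofs rest on two results about a transitive permutation group of degree $q$. Its diameter is at most $q^{O(\log q)}$, which improves the bound of Helfgott and Seress. It contains a family of $q^{O(\log q)}$ elements acting uniformly, while $q^{(\log q)^{1-o(1)}}$ elements may be needed, which disproves a conjecture of Kuperberg, Lovett, and Peled.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
The classical goal in periodic assignment is to use few resources, such as vehicles in the work of Orlin~\cite{orlin} or processors in that of Korst, Aarts, Lenstra, and Wessels~\cite{korst}. Motivated by crew rostering, Gachet and Meunier~\cite{GM} added the requirement that every task be shared evenly among the workers in the long run.

They studied two versions of this problem. In the {\em basic} version, a worker only has to avoid overlapping tasks. This version is well understood: if $q$ workers can be given a balanced assignment, then they can be given one of period $q$~\cite[Theorem~1.1]{GM}, which is optimal, and van Lieshout and van Rossum~\cite{vLvR} minimize the number of workers in time $O(n\log n)$ for $n$ tasks. In the {\em extended} version, the permitted weekly schedules form an arbitrary set. Gachet and Meunier bound the period by $q^2q!$ in this case~\cite[Theorem~1.3]{GM}, and close their paper by asking whether this bound is tight. We know of no later improvement, and of no superpolynomial lower bound.

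We show that the worst-case period in the extended version is $\exp\bigl((\log q)^{2+o(1)}\bigr)$. On the way, we obtain two results on permutation groups that do not refer to scheduling.

\subsection{Problem formulation and main results}
We use the model of~\cite{GM}. An {\em instance} has $q$ workers, forming the set $[q]$, and $n\geq1$ tasks. Task $i$ is an interval $[s_i,e_i)\subseteq(-1,1)$ with $e_i\in(0,1]$ and $e_i-s_i\leq1$, and its $r$th occurrence is $[s_i+r,e_i+r)$. Let $U=\{i\in[n]\colon s_i\leq0\}$ be the set of tasks in progress when a week begins.

A {\em schedule} is a pair $(T,W)$ with $T\subseteq[n]$, $W\subseteq U$, and $|W|\leq1$. It is {\em non-overlapping} if the intervals $[s_i,e_i)$ for $i\in T$ and $[s_i+1,e_i+1)$ for $i\in W$ are pairwise disjoint. The instance also specifies a set $\calS$ of non-overlapping schedules.

An {\em assignment} is a map $f\colon[n]\times\Z_{>0}\to[q]$, which gives the $r$th occurrence of task $i$ to worker $f(i,r)$. It is {\em feasible} if
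\begin{equation}\label{eq:schedule}
\bigl(\{i\in[n]\colon f(i,r)=j\},\ \{i\in U\colon f(i,r+1)=j\}\bigr)\in\calS
\end{equation}
for every worker $j$ and every week $r$. It is {\em balanced} if, for all $i$ and $j$, the set $\{r\colon f(i,r)=j\}$ has density $1/q$. It has {\em period} $h$ if $f(i,r+h)=f(i,r)$ for all $i$ and $r$.

Throughout the paper, logarithms are natural and all constants, including those in $O(\cdot)$, are absolute. Our main result is the following.

\begin{theorem}\label{thm:upper}
There is a constant $C$ such that every instance with $q$ workers that has a balanced feasible assignment has one with period at most $q^{C\log q}$.
\end{theorem}

The bound depends neither on $n$ nor on $\calS$. It replaces $q^2q!$ in Theorems~1.3 and~1.4 of~\cite{GM}, and answers the question of that paper in the negative. The next theorem shows that it is close to optimal. For large $q$, set
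\[
\Lambda(q)=\exp\left(\frac{(\log q)^2}{(\log\log q)^2\,\log\log\log q}\right).
\]

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that, for every large $q$, some instance with at most $q$ workers and at most $5q$ tasks has a balanced feasible assignment, but none with period less than $\Lambda(q)^c$.
\end{theorem}

Denote by $h^\star(q)$ the largest value of the shortest period of a balanced feasible assignment, over all instances with at most $q$ workers that have such an assignment. The two theorems give
\[
\lim_{q\to+\infty}\frac{\log\log h^\star(q)}{\log\log q}=2\,.
\]

\subsection{Two results on permutation groups}
The permutations that the workers can undergo from one week to the next generate a group. The period is controlled by two parameters of this group.

The first one is the diameter. Given a generating set $S$ of a finite group $G$, the {\em length} of $g\in G$ is the least number of factors from $S\cup S^{-1}$ whose product is $g$. We write $\diam(G)$ for the maximum length over all $g$ and all $S$.

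\begin{theorem}\label{thm:diam}
Every transitive permutation group $G$ of degree $q$ satisfies $\diam(G)\leq q^{O(\log q)}$.
\end{theorem}

The main case is that of the symmetric and alternating groups. For these, Babai and Seress~\cite{BS88} proved the bound $\exp((1+o(1))\sqrt{q\log q})$. Helfgott and Seress~\cite{HS} obtained $\exp(O((\log q)^4\log\log q))$, also for all transitive groups. Their bound is reported as the best known for alternating groups by Eberhard, Maini, Sabatini, and Tracey~\cite{EMST}, who reduce the transitive case to that of simple groups. A polynomial bound is conjectured. Our proof for symmetric and alternating groups is elementary. The passage to other transitive groups, like the upper bound in the next theorem, relies on results that use the classification of finite simple groups.

To define the second parameter, let a group $G$ act on a finite set $V$. A {\em family} is a finite non-empty multiset. A family $X$ of elements of $G$ is {\em uniform} if, for each $v\in V$ and for $x$ drawn uniformly from $X$, the point $x(v)$ is uniformly distributed on the $G$-orbit of $v$.

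\begin{theorem}\label{thm:uniform}
The following statements hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{it:unif-upper} Every transitive permutation group of degree $q$ has a uniform family of size at most $q^{O(\log q)}$.
\item\label{it:unif-lower} There is a constant $c>0$ such that, for every large $q$, some transitive permutation group of degree at most $q$, generated by at most four elements, has no uniform family of size less than $\Lambda(q)^c$.
\end{enumerate}
\end{theorem}

Kuperberg, Lovett, and Peled~\cite{KLP} found uniform families of polynomial size for symmetric groups acting on tuples. They conjectured that polynomial size can be achieved for every transitive action~\cite[Conjecture~5.1]{KLP}. Statement~\ref{it:unif-lower} disproves this conjecture. The obstruction is one of divisibility. Obstructions of this kind were used by M\"uller and Nagy~\cite{MN} to rule out uniform families of size exactly $q$.

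\section{Main tools}

\subsection{Encoding assignments by permutations}\label{sec:plans}
This subsection recasts the constructions of~\cite[Section~2]{GM}. All tasks of $U$ contain the time $0$, so a feasible assignment can exist only if $|U|\leq q$. Assume this, and extend $U$ to a set $V$ of $q$ {\em positions}. The positions in $V\setminus U$ stand for being idle when the week begins.

A {\em plan} is a pair $(u,\sigma)$, where $u\colon[n]\to V$ is the identity on $U$, where $\sigma\in\Sym(V)$, and where
\[
\bigl(u^{-1}(v),\ \{\sigma(v)\}\cap U\bigr)\in\calS\quad\text{for all }v\in V.
\]
In words, the worker in position $v$ performs the tasks of $u^{-1}(v)$ and moves to position $\sigma(v)$.

\begin{lemma}\label{lem:plans}
An assignment $f$ is feasible if and only if there are plans $(u_r,\sigma_r)$ and bijections $\eta_r\colon[q]\to V$ such that
\begin{equation}\label{eq:plans}
\eta_{r+1}=\sigma_r\circ\eta_r\quad\text{and}\quad\eta_r(f(i,r))=u_r(i)\qquad\text{for all $i\in[n]$ and $r\in\Z_{>0}$.}
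\end{equation}
\end{lemma}

\begin{proof}
Suppose that~\eqref{eq:plans} holds and that each $u_r$ is the identity on $U$. Then the pair in~\eqref{eq:schedule} equals $(u_r^{-1}(v),\{\sigma_r(v)\}\cap U)$ with $v=\eta_r(j)$. Hence $f$ is feasible exactly when all the $(u_r,\sigma_r)$ are plans. This gives one implication. For the other, let $f$ be feasible. Then $f(\cdot,r)$ is injective on $U$, so we can choose bijections $\eta_r$ with $\eta_r(f(i,r))=i$ for $i\in U$, and define $u_r$ and $\sigma_r$ by~\eqref{eq:plans}.
\end{proof}

\subsection{Results from the literature}
We use Schreier's lemma: if every coset of a subgroup contains an element of length at most $r$, then the subgroup is generated by elements of length at most $2r+1$. For a normal subgroup $N$ of $G$, it gives (see~\cite[Lemma~5.1]{BS92})
\begin{equation}\label{eq:schreier}
2\diam(G)+1\leq\bigl(2\diam(N)+1\bigr)\bigl(2\diam(G/N)+1\bigr).
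\end{equation}
We also need the following facts.

\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F:dona} For a finite simple group $T$ and $a\geq1$, we have $\diam(T^a)=O(a^3\diam(T)\log|T|)$ (Dona~\cite[Theorem~1.1]{dona}).
\item\label{F:babai} If $S$ generates a finite group $G$, then every element of $G$ is a product of at most $O(\diam(G)(\log|G|)^2)$ elements of $S$, without inverses (Babai~\cite[Corollary~2.3]{babai}).
\item\label{F:primitive} Let $P$ be a primitive group of degree $m\geq2$. Its composition length is $O(\log m)$ (see~\cite{GPRV}). Moreover, either $|P|\leq m^{O(\log m)}$, or $\Alt(a)^b\leq P\leq\Sym(a)\wr\Sym(b)$ with $a\geq5$ and $a^b\leq m$ (Mar\'oti~\cite[Theorem~1.1]{maroti}).
\item\label{F:index} If $m\geq10$ and $1\leq t\leq m/2$, then every subgroup of $\Alt(m)$ of index less than $\frac12\binom mt$ contains the pointwise stabilizer of some $t$ points~\cite[Theorem~5.2A]{DM}.
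\item\label{F:klp} There is a constant $c_1$ with the following properties~\cite[Theorems~1.1 and~1.6]{KLP}. For $a\geq2$ and $1\leq s\leq k$, some family of at most $(c_1ak)^{c_1s}$ elements of $[a]^k$ has its projection on any $s$ coordinates uniformly distributed on $[a]^s$. For $1\leq t\leq m$, the action of $\Sym(m)$ on $t$-tuples of distinct points has a uniform family of size at most $(c_1m)^{c_1t}$.
\item\label{F:apr} There is a constant $c_0>0$ such that, for every large $x$, there is a positive integer $L\leq(\log x)^{c_0\log\log\log x}$ for which the product of the primes $p$ with $p-1\mid L$ exceeds $x$ (Adleman, Pomerance, and Rumely~\cite[Theorem~3]{APR}).
\end{enumerate}

\section{Proof of Theorem~\texorpdfstring{\ref{thm:diam}}{1.3}}

Until Section~\ref{sec:transitive}, the group $G$ is $\Alt(\Omega)$ or $\Sym(\Omega)$, the degree $m=|\Omega|$ is large, and lengths refer to a fixed generating set. Set
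\[
d=\lceil80\log m\rceil\quad\text{and}\quad r_0=m^{2d+6}.
\]
For $j\leq m-2$, any $j$-tuple of distinct points can be sent to any other by an element of length less than $m^j$, because there are at most $m^j$ such tuples.

Let $x,y\in\Omega$ be distinct and let $T\subseteq\Omega\setminus\{x,y\}$. The triple $(T,x,y)$ is {\em $r$-realizable} if some element of length at most $r$ fixes $T$ pointwise and sends $x$ to $y$. For $0\leq k\leq m-2$, denote by $p(k,r)$ the proportion of $r$-realizable triples among those with $|T|=k$. It is non-increasing in $k$ and non-decreasing in $r$, and $p(d,r_0)=1$.

The proof alternates two steps. In the first, $k$ increases by about $k\log k/\log m$, and $p$ drops from almost $1$ to about $k^{-3}$. In the second, $k$ decreases by a smaller amount and $p$ returns to almost $1$.

The first step combines a chain of stabilizers with long orbits and an argument of Bochert~\cite{bochert}, as do Pyber~\cite{pyber} and Helfgott and Seress~\cite{HS}. The second step is the new ingredient. It applies to word lengths the principle that symmetry forces a sharp threshold, due to Friedgut and Kalai~\cite{FK} and Bourgain and Kalai~\cite{BK}. The symmetry is supplied by a short random walk, a device used by Babai, Beals, and Seress~\cite{BBS}.

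\subsection{Fixing more points}

\begin{lemma}\label{lem:bochert}
Let $3\leq k\leq m-2$ and $k\leq\ell\leq m$. Suppose that $p(k,r)\geq1-\frac1{4k}$ and $2^km^{\ell-k}<\lceil\ell/2\rceil!$. Then, for at least half of the $\ell$-subsets $Z$ of $\Omega$, some element of length at most $8kr$ stabilizes $Z$ and induces a $3$-cycle on it. In particular, $p(\ell-3,8kr)\geq\frac1{2\ell^3}$.
\end{lemma}

\begin{proof}
Draw distinct points $z_1,\ldots,z_\ell$ uniformly at random and let $Z$ be the set they form. For $i\leq k$, let $O_i$ be the set of images of $z_i$ under the elements of length at most $r$ that fix $z_1,\ldots,z_{i-1}$. It contains $z_i$. The expected number of points outside $O_i\cup\{z_1,\ldots,z_i\}$ is $(m-i)(1-p(i-1,r))\leq(m-i)/(4k)$. By Markov's inequality and a union bound, with probability at least $1/2$ we have $|O_i|\geq(m-i+1)/2$ for all $i\leq k$. Fix such an outcome.

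For each $i$ and each point of $O_i$, choose one element $g_i$ as above sending $z_i$ to this point. The products $g_1\cdots g_k$ have length at most $kr$. They have pairwise distinct restrictions to $Z$: if two sequences of choices first differ at index $i$, then the images of $z_i$ differ. By the pigeonhole principle, some $\ell$-set $Z'$ is the image of $Z$ under at least
\[
\frac{2^{-k}\,m(m-1)\cdots(m-k+1)}{\binom m\ell}\geq\frac{\ell!}{2^km^{\ell-k}}>\frac{\ell!}{\lceil\ell/2\rceil!}
\]
of these products.

Call $Y\subseteq Z$ {\em active} if some element of length at most $2kr$ stabilizes $Z$ and induces on it a non-trivial permutation with support in $Y$. Every $Y$ with $|Y|\geq\ell/2$ is active. Indeed, there are only $\ell!/|Y|!$ injections from $Z\setminus Y$ to $Z'$, so two of the above products, say $g$ and $g'$, agree on $Z\setminus Y$, and $g^{-1}g'$ is a witness.

Let $Y$ be a maximal set that is not active. Then $|Y|<\ell/2$, so $Z\setminus Y$ is active. Take a witness $a$ and a point $z\in Z$ moved by $a$. The set $Y\cup\{z\}$ is active, and any witness $b$ moves $z$. The supports of $a$ and $b$ on $Z$ thus meet exactly in $z$. Hence their commutator, of length at most $8kr$, induces a $3$-cycle on $Z$.

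For the last assertion, draw $Z$ and three distinct points $x,y,z$ of $Z$ uniformly at random. The triple $(Z\setminus\{x,y,z\},x,y)$ is then uniformly distributed. It is $8kr$-realizable whenever $Z$ has a $3$-cycle as above and this cycle is $(x\;y\;z)$.
\end{proof}

\subsection{A sharp threshold}
For a finite set $\Omega'$, let $E_j$ be the space of real functions on its $j$-subsets, with the inner product $\langle\varphi,\psi\rangle=\E[\varphi\psi]$ for the uniform distribution. For $\varphi\in E_k$ and $j\leq k$, define $D_j\varphi\in E_j$ by letting $D_j\varphi(T)$ be the average of $\varphi$ over the $k$-sets containing $T$. The map $D_j$ preserves means, does not increase norms, and commutes with permutations of $\Omega'$. The next estimate is standard in the theory of the Johnson scheme. We include a proof.

\begin{lemma}\label{lem:johnson}
Let $d\leq k'\leq k\leq|\Omega'|$ and $\varphi\in E_k$. If $D_d\varphi=0$, then $\|D_{k'}\varphi\|^2\leq e^{-d(k-k')/k}\|\varphi\|^2$.
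\end{lemma}

\begin{proof}
Put $a_j=\|D_j\varphi\|^2$. Fix $j$ with $d<j<k$ and let $\psi=D_j\varphi$. Let $b$ be the average of $\psi(T)\psi(T')$ over the pairs of $j$-sets with $|T\cap T'|=j-1$. We have $b\leq a_j$ by the Cauchy--Schwarz inequality. Since $a_{j-1}$ is a convex combination of $a_j$ and $b$, we get $b\leq a_{j-1}$.

Let $\psi^\uparrow\in E_{j+1}$ map a set to the average of $\psi$ over its $j$-subsets. Then $\|\psi^\uparrow\|^2=(a_j+jb)/(j+1)$ and $a_j=\langle D_{j+1}\varphi,\psi^\uparrow\rangle$. Therefore
\begin{equation}\label{eq:recursion}
(j+1)\,a_j^2\leq a_{j+1}\,(a_j+ja_{j-1})\,.
\end{equation}
We claim that $(j+1)a_j\leq(j-d)a_{j+1}$ for $d\leq j<k$. This holds for $j=d$ because $a_d=0$. If it holds for $j-1$, then $a_j+ja_{j-1}\leq(j-d)a_j$, and~\eqref{eq:recursion} gives it for $j$. Consequently $a_j\leq(1-d/k)a_{j+1}$ for $d\leq j<k$, and the lemma follows.
\end{proof}

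\begin{lemma}\label{lem:threshold}
For $d\leq k'\leq k\leq m-2$ and every $r\geq0$, we have
\[
p(k,r)\bigl(1-p(k',r+r_0)\bigr)\leq4e^{-d(k-k')/k}.
\]
\end{lemma}

\begin{proof}
Choose distinct points $x,y$ such that the proportion $\alpha$ of $k$-subsets $T$ of $\Omega'=\Omega\setminus\{x,y\}$ with $(T,x,y)$ $r$-realizable is at least $p(k,r)$. Let $\varphi\in E_k$ be the indicator of these subsets. Put $r'=r+16m^{2d+5}$. Let $\psi\in E_{k'}$ be the indicator of the $k'$-sets $T'$ such that $(T',x,y)$ is not $r'$-realizable, and let $\beta$ be its mean. Conjugating by an element of length at most $m^2$, we can replace $(x,y)$ by any other pair. As $r'+2m^2\leq r+r_0$, this gives $1-p(k',r+r_0)\leq\beta$. It is thus enough to bound $\alpha\beta$.

First, we set up a random walk. The subgroup $G'$ fixing $x$ and $y$ contains $\Alt(\Omega')$. By Schreier's lemma, it is generated by a set $S'$ of elements of length at most $2m^2$. Taking $S'$ minimal, we have $|S'|\leq\log_2m!\leq m^2$. Let permutations act on functions by $(g\chi)(T)=\chi(g^{-1}T)$. On each $E_j$, the operator
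\[
M=\frac1{4|S'|}\sum_{s\in S'}(2\id+s+s^{-1})
\]
is self-adjoint, with eigenvalues in $[0,1]$.

Let $\chi\in E_d$ be non-zero with mean zero. It has absolute value at least $\|\chi\|$ on some $d$-set, and the opposite sign on another. These two sets are joined by a simple path with fewer than $m^d$ edges of the form $\{T,sT\}$, where $s\in S'$. The Cauchy--Schwarz inequality along this path yields
\[
\langle\chi-M\chi,\chi\rangle=\frac1{4|S'|}\sum_{s\in S'}\|\chi-s\chi\|^2\geq\frac{\|\chi\|^2}{4m^{2d+2}}\,.
\]
Hence, for $\tau=4m^{2d+3}$, all eigenvalues of $M^\tau$ on the mean-zero functions of $E_d$ are at most $e^{-m}$.

Second, we claim that
\begin{equation}\label{eq:orthogonal}
\langle D_{k'}M^\tau\varphi,\psi\rangle=0\,.
\end{equation}
The operator $M^\tau$ is a convex combination of elements $g\in G'$ of length at most $8m^{2d+5}$. If $(g\varphi)(T)=1$, then some $w$ of length at most $r$ fixes $g^{-1}T$ pointwise and sends $x$ to $y$. The element $gwg^{-1}$ has length at most $r'$, fixes $T$ pointwise, and sends $x$ to $y$. So $\psi$ vanishes on all $k'$-subsets of $T$. This shows that $\langle D_{k'}(g\varphi),\psi\rangle=0$, whence~\eqref{eq:orthogonal}.

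Third, we split $\varphi$. The space $E_k$ is the orthogonal sum of three $M$-invariant subspaces: the constants, the kernel $K$ of $D_d$, and the orthogonal complement $K'$ of these two. Write $\varphi=\alpha+\varphi_1+\varphi_2$ with $\varphi_1\in K$ and $\varphi_2\in K'$. Both $\varphi_1$ and $\varphi_2$ have norm at most $\|\varphi\|=\sqrt\alpha$. Since $M^\tau\varphi_1\in K$, Lemma~\ref{lem:johnson} gives
\[
\|D_{k'}M^\tau\varphi_1\|\leq e^{-d(k-k')/(2k)}\sqrt\alpha\,.
\]
The map $D_d$ commutes with $M$ and embeds $K'$ in the mean-zero functions of $E_d$. Thus the eigenvalues of $M^\tau$ on $K'$ are at most $e^{-m}$, and $\|D_{k'}M^\tau\varphi_2\|\leq e^{-m}\sqrt\alpha$. As $\|\psi\|=\sqrt\beta$, equation~\eqref{eq:orthogonal} implies
\[
\alpha\beta\leq\bigl(e^{-d(k-k')/(2k)}+e^{-m}\bigr)\sqrt{\alpha\beta}\leq2e^{-d(k-k')/(2k)}\sqrt{\alpha\beta}\,,
\]
which is the required bound.
\end{proof}

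\subsection{Symmetric and alternating groups}

\begin{proposition}\label{prop:alt}
The groups $\Alt(m)$ and $\Sym(m)$ have diameter at most $m^{200\log m+O(1)}$.
\end{proposition}

\begin{proof}
We may assume that $m$ is large. Call a pair $(k,r)$ {\em good} if $d\leq k\leq m-2$, $r\geq r_0$, and $p(k,r)\geq1-\frac1{4k}$. The pair $(d,r_0)$ is good. Given a good pair $(k,r)$, put
\[
\xi=\frac{k\log k}{\log m}\quad\text{and}\quad\ell=\min\bigl(m,\,k+\lfloor\xi/4\rfloor\bigr).
\]
We have $80\log d\leq\xi\leq k$, so both $\xi$ and $k$ are large. Lemma~\ref{lem:bochert} applies, because
\[
2^km^{\ell-k}\leq2^kk^{k/4}<\Bigl(\frac k{2e}\Bigr)^{k/2}\leq\lceil\ell/2\rceil!\,.
\]
If $\ell=m$, it provides a $3$-cycle of length at most $8mr$, and we stop.

Otherwise, let $k'=k+\lceil\xi/10\rceil$. Then $\ell-3-k'\geq\xi/8$ and $k'\leq\ell\leq2k$, so
\[
\frac{d(\ell-3-k')}{\ell-3}\geq\frac{80\,\xi\log m}{16k}=5\log k\,.
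\]
Lemma~\ref{lem:bochert} gives $p(\ell-3,8kr)\geq1/(2\ell^3)$. Applying Lemma~\ref{lem:threshold} with the sizes $\ell-3$ and $k'$, we get
\[
1-p(k',8kr+r_0)\leq8\ell^3k^{-5}\leq64k^{-2}\leq\frac1{4k'}\,.
\]
Since $8kr+r_0\leq k^2r$, the pair $(k',k^2r)$ is good, and we continue with it.

In such a step, we have
\[
\log\frac{k'}k\geq\log\Bigl(1+\frac{\log k}{10\log m}\Bigr)\geq\frac{\log k}{20\log m}\,.
\]
So $r$ is multiplied by $k^2\leq(k'/k)^{40\log m}$. The process stops because $k$ increases, and by telescoping it stops with $r\leq r_0m^{40\log m}$. We obtain a $3$-cycle of length at most $m^{200\log m+O(1)}$. Every $3$-cycle is conjugate to it by an element of length at most $m^3$, and every even permutation is a product of at most $m$ $3$-cycles. If $G=\Sym(\Omega)$, an odd permutation requires one more generator.
\end{proof}

\subsection{Transitive groups}\label{sec:transitive}
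The reduction below follows the approach of Babai and Seress~\cite{BS92}. A stronger reduction is proved in~\cite{EMST}, but we do not need it.

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
Let $G$ be transitive on a set $V$ of size $q\geq2$. Take a maximal chain of $G$-invariant partitions $\calB_0,\ldots,\calB_\ell$, going from $\{V\}$ to the partition into singletons. The stabilizer of a block of $\calB_{i-1}$ induces a primitive group $P_i$ on the blocks of $\calB_i$ that it contains. The degrees $m_i$ of these groups have product $q$. Let $K_i$ be the kernel of the action of $G$ on $\calB_i$.

Fix $i$. The group $K=K_{i-1}/K_i$ embeds in $P_i^{\,e}$, where $e=|\calB_{i-1}|\leq q$, and each of its projections is normal in $P_i$. Take a composition series $(Q_j)$ of $P_i$, with factors $T_j=Q_j/Q_{j+1}$. The groups $K\cap Q_j^{\,e}$ form a subnormal series of $K$, whose $j$th factor embeds in $T_j^{\,e}$. Each projection of $K\cap Q_j^{\,e}$ is subnormal in $P_i$, hence in $Q_j$, so its image in $T_j$ is trivial or equal to $T_j$. The $j$th factor is therefore a subdirect product of copies of $T_j$, and so it is isomorphic to $T_j^{\,a}$ for some $0\leq a\leq q$.

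Thus $G$ has a subnormal series with one factor $T^a$ for each composition factor $T$ of each $P_i$, counted with multiplicity. By~\ref{F:primitive}, there are $O(\sum_i\log m_i)=O(\log q)$ factors. By~\ref{F:dona}, each satisfies $2\diam(T^a)+1\leq q^{O(1)}\diam(T)$. Iterating~\eqref{eq:schreier}, we find
\[
\diam(G)\leq q^{O(\log q)}\prod_{i=1}^\ell\ \prod_{T}\diam(T)\,,
\]
where $T$ runs over the composition factors of $P_i$.

It remains to check that the inner product is at most $m_i^{O(\log m_i)}$. In the first case of~\ref{F:primitive}, it is at most $|P_i|$. In the second case, the $b$ factors $\Alt(a)$ of $\Alt(a)^b$ contribute $a^{O(b\log a)}$ by Proposition~\ref{prop:alt}, and the other factors contribute at most $2^bb!$. Both quantities are at most $m_i^{O(\log m_i)}$, since $a^b\leq m_i$.
\end{proof}

\section{Proof of Theorem~\texorpdfstring{\ref{thm:uniform}}{1.4}}

\subsection{Building a small uniform family}
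We treat simple groups first, then minimal normal subgroups, and conclude by induction.

\begin{lemma}\label{lem:simple}
Let $T$ be a non-abelian simple group of permutations of a set of size $q$, not necessarily transitive. Let $\mu$ be the least index of a proper subgroup of $T$. Then $T$ has a uniform family of size at most $\mu^{O(\log q)}$.
\end{lemma}

\begin{proof}
We have $5\leq\mu\leq q$, and $T$ has a faithful primitive action of degree $\mu$. Put $t=\lceil\log_2q\rceil+1$. If $T$ is not alternating, then $|T|\leq\mu^{O(\log\mu)}$ by~\ref{F:primitive}. If $T\cong\Alt(\mu)$ with $\mu<4t$, then $|T|\leq\mu^{4t}$. In both cases, $T$ itself is a suitable family.

Suppose now that $T\cong\Alt(\mu)$ with $\mu\geq4t$. Since $\frac12\binom\mu t\geq\frac12 4^t>q$, fact~\ref{F:index} shows that each orbit of $T$ is an equivariant image of the set of $t$-tuples of distinct elements of $[\mu]$. It is thus enough to find a family that is uniform on these tuples. By~\ref{F:klp}, there is such a family $X$ in $\Sym(\mu)$, of size $\mu^{O(t)}$.

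To correct the parities, let $E$ be the group generated by $t+1$ disjoint transpositions. Consider the family of all even products $ex$, with $e\in E$ and $x\in X$. It has size $2^t|X|$. For every tuple $z$ and every $x\in X$, one of the $t+1$ transpositions fixes the tuple $x(z)$. Hence prescribing the parity of $e$ does not change the distribution of $ex(z)$. Without this restriction, and with $x$ random, the distribution is uniform. The family is therefore uniform.
\end{proof}

\begin{lemma}\label{lem:normal}
Let $G$ be transitive of degree $q\geq2$, and let $N$ be a minimal normal subgroup of $G$, with orbits of size $b$. Then $N$ has a uniform family of size at most $b^{O(\log q)}$.
\end{lemma}

\begin{proof}
Note that $b\geq2$. Suppose first that $N$ is abelian, hence a vector space over some $\F_p$. On each of its $q/b$ orbits, it acts regularly through a quotient of order $b$. Let $e$ be the least integer with $p^e\geq q$. A uniformly random linear map $\F_p^e\to N$ fails to be onto a given one of these quotients with probability at most $(b-1)p^{-e}$. So some linear map is onto all of them. Its values form a uniform family of size $p^e\leq q^2\leq b^{3\log q}$.

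Suppose now that $N=T_1\times\cdots\times T_k$, where the $T_i$ are non-abelian simple groups, conjugate in $G$. Let $\mu$ be the least index of a proper subgroup of $T_1$. We have $5\leq\mu\leq b$ and $k\leq\log_2q!\leq q^2$. For $J\subseteq[k]$, write $T_J=\prod_{i\in J}T_i$.

We claim that, for every orbit $O$ of $N$, the set $I$ of indices $i$ such that $T_i$ acts non-trivially on $O$ has size at most $2\log b/\log\mu$. Choose a minimal $J\subseteq I$ with $T_J$ transitive on $O$. Start from the stabilizer in $N$ of a point of $O$, and multiply it successively by the $T_j$ with $j\in J$. By minimality, this gives a strictly increasing chain of subgroups. Each index in the chain is the index of a proper subgroup of some $T_j$, so $\mu^{|J|}\leq b$. The group $T_{I\setminus J}$ acts faithfully on $O$ and centralizes the transitive group $T_J$. It is thus semiregular, and $\mu^{|I\setminus J|}\leq b$. This proves the claim.

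By Lemma~\ref{lem:simple} and conjugation, the groups $T_i$ have uniform families $X_i$ of a common size $a\leq\mu^{O(\log q)}$. Put $s=\min(k,\lfloor2\log b/\log\mu\rfloor)$. By~\ref{F:klp}, there is a family of tuples $(x_1,\ldots,x_k)\in X_1\times\cdots\times X_k$ in which any $s$ coordinates are independent and uniformly distributed, and whose size is at most
\[
(c_1ak)^{c_1s}\leq\mu^{O(s\log q)}\leq b^{O(\log q)}.
\]
Consider the products $x_1\cdots x_k$. On a given orbit, at most $s$ of the factors matter, and these are independent. Replacing them one by one with uniformly random elements of the corresponding $T_i$ does not change the distribution of the image of a point. The products thus form a uniform family for $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}\ref{it:unif-upper}]
Let $C$ be the constant implicit in Lemma~\ref{lem:normal}. We prove the bound $q^{C\log q}$ by induction on $q$, the case $q=1$ being trivial. Take $N$ and $b$ as in that lemma, and let $X$ be the family it provides. The group $G$ permutes the $q/b$ orbits of $N$ transitively. Lift to $G$ a uniform family $Y$ for this action, given by induction.

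For a point $v$ and a random $y\in Y$, the point $y(v)$ lies in a uniformly distributed orbit of $N$. A random $x\in X$ then sends it to a uniformly distributed point of that orbit. The products $xy$ therefore form a uniform family, of size at most $b^{C\log q}(q/b)^{C\log(q/b)}\leq q^{C\log q}$.
\end{proof}

\subsection{Groups with no small uniform family}
The idea is to let a single small group of monomial matrices create a divisibility obstruction for many primes at once.

\begin{lemma}\label{lem:divisible}
Let $Q>1$ be squarefree, and let $L$ be a positive integer divisible by $p-1$ for every prime $p\mid Q$. Let $a\geq1$ and $t=2^a-1$. There is a transitive permutation group of degree at most $(Lt)^tQ^a$, generated by at most four elements, in which the size of every uniform family is a multiple of $Q^t$.
\end{lemma}

\begin{proof}
Let $R=\Z/Q\Z$, and let $\omega\in R$ be a primitive root modulo every prime $p\mid Q$. Then $\omega^L=1$. Let $H$ be the group of $t\times t$ monomial matrices whose non-zero entries are powers of $\omega$. Its order is at most $L^tt!\leq(Lt)^t$. Partition $[t]$ into sets $I_0,\ldots,I_{a-1}$ with $|I_j|=2^j$, and define a surjective linear map $A\colon R^t\to R^a$ by $(Ax)_j=\sum_{i\in I_j}x_i$.

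For $x\in R^t$ and $g\in H$, define a permutation of $V=H\times R^a$ by
\[
\gamma_{x,g}(g',y)=\bigl(gg',\ y+A(gg')^{-1}x\bigr).
\]
We have $\gamma_{x_1,g_1}\gamma_{x_2,g_2}=\gamma_{x_1+g_1x_2,\,g_1g_2}$, so this is an action of $R^t\rtimes H$. It is transitive because $A$ is surjective. The group $R^t\rtimes H$ is generated by a basis vector, the matrix $\mathrm{diag}(\omega,1,\ldots,1)$, and two permutation matrices.

Let $X$ be a uniform family, viewed as a family of pairs $(x,g)$. Let $X_0$ be the multiset of the vectors $x$ in the pairs with $g=\id$. Fix $g'\in H$ and $y\in R^a$. Exactly $|X|/|V|$ members of $X$ send $(g',0)$ to $(g',y)$, and they correspond to the $x\in X_0$ with $A(g')^{-1}x=y$. It follows that $|X|=|H|\,|X_0|$. It also follows that, for every $g\in H$ and for $x$ drawn uniformly from $X_0$, the vector $Agx$ is uniformly distributed on $R^a$.

Fix a prime $p\mid Q$ and a non-zero linear form $\phi$ on $\F_p^t$. Write the number of its non-zero coefficients in binary as $\sum_{j\in J}2^j$, where $J\subseteq\{0,\ldots,a-1\}$ is non-empty. Some $g\in H$ multiplies the corresponding coordinates by these coefficients modulo $p$ and moves them onto $\bigcup_{j\in J}I_j$. For this $g$, we have
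\[
\phi(x\bmod p)\equiv\sum_{j\in J}(Agx)_j\pmod p\qquad\text{for all }x\in R^t.
\]
Hence $\phi(x\bmod p)$ is uniformly distributed on $\F_p$ when $x$ is drawn from $X_0$. Since $\phi$ is arbitrary, all non-trivial Fourier coefficients of the distribution of $x\bmod p$ vanish. This distribution is thus uniform on $\F_p^t$, and $p^t$ divides $|X_0|$. This holds for every prime $p\mid Q$, so $Q^t$ divides $|X|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}\ref{it:unif-lower}]
Write $\lambda_1=\log q$, $\lambda_2=\log\lambda_1$, and $\lambda_3=\log\lambda_2$. Apply~\ref{F:apr} with $x=\exp(\lambda_1/(8\lambda_2))$. It gives an integer $L\leq\exp(c_0\lambda_2\lambda_3)$, and $L+1\leq x$ for large $q$. Multiplying the primes $p$ with $p-1\mid L$ until the product exceeds $x$, we get a squarefree integer $Q$ with $x<Q\leq x^2$.

Let $t=2^a-1$ be the largest integer of this form that is at most
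\[
\theta=\frac{\lambda_1}{2(c_0+1)\lambda_2\lambda_3}\,.
\]
For large $q$, we have $t\geq\theta/3$, $\log t\leq\lambda_2\lambda_3$, and $a\leq2\lambda_2$. Therefore
\[
(Lt)^t\leq\exp\bigl(\theta(c_0+1)\lambda_2\lambda_3\bigr)=\sqrt q\quad\text{and}\quad Q^a\leq x^{4\lambda_2}=\sqrt q\,.
\]
The group of Lemma~\ref{lem:divisible} thus has degree at most $q$. Its uniform families have size at least $Q^t\geq x^{\theta/3}=\Lambda(q)^c$, with $c=1/(48(c_0+1))$.
\end{proof}

\section{Moving pebbles along a short closed walk}

Put a pebble on each element of a finite set $V$, and let $S\subseteq\Sym(V)$. A sequence $\sigma_1,\ldots,\sigma_h$ of elements of $S$ moves the pebbles: just before the $r$th move, the pebble that started on $v$ is on $g_r(v)$, where $g_1=\id$ and $g_{r+1}=\sigma_rg_r$. We call the sequence {\em fair} if $h\geq1$, if $g_{h+1}=\id$, and if the family $(g_r)_{r\colon\sigma_r=\sigma}$ is uniform for every $\sigma$ that occurs in it.

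This is a variant of the pebble problem of~\cite[Section~5]{GM}, in which we do not ask that different elements of $S$ be used equally often. The solution given there traverses a whole Cayley graph. We only use a few translates of one short closed walk.

\begin{proposition}\label{prop:pebbles}
Let $S$ generate a transitive group $G$ of degree $q\geq2$. Suppose that $G$ has a uniform family of size $N$, and that each element of $G$ is a product of at most $\Delta$ elements of $S$. Then there is a fair sequence with at most $N^2\Delta$ terms.
\end{proposition}

\begin{proof}
Let $x_1,\ldots,x_N$ be a uniform family. Its members are not all equal, since $q\geq2$. Consider the directed graph on $G$ with an arc labeled $\sigma$ from $g$ to $\sigma g$, for all $g\in G$ and $\sigma\in S$. It has a closed walk $w_0,w_1,\ldots,w_\ell=w_0$ that visits $x_1^{-1},\ldots,x_N^{-1}$, with $1\leq\ell\leq N\Delta$.

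For each $i$, the sequence $w_0x_i,\ldots,w_\ell x_i$ is a closed walk with the same labels, and it passes through $\id$. Start each of these $N$ walks at $\id$ and concatenate them. We get a closed walk from $\id$ with $N\ell$ arcs. Let $\sigma_1,\ldots,\sigma_{N\ell}$ be its labels, so that its vertices are the $g_r$.

The tails of its arcs labeled $\sigma$ form the multiset union of the families $(w_kx_i)_{i\in[N]}$, over the indices $k$ such that the arc from $w_k$ to $w_{k+1}$ has label $\sigma$. Each of these families is uniform, and so is their union.
\end{proof}

\section{Proofs of Theorems~\texorpdfstring{\ref{thm:upper}}{1.1} and~\texorpdfstring{\ref{thm:lower}}{1.2}}

For an instance with $|U|\leq q$, take $V$ as in Section~\ref{sec:plans}. The {\em group of the instance} is the subgroup of $\Sym(V)$ generated by the permutations that occur in plans.

\begin{lemma}\label{lem:periodic}
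If an instance with $q\geq2$ workers has a transitive group, then it has a balanced feasible assignment with period at most $q^{O(\log q)}$.
\end{lemma}

\begin{proof}
Let $S$ be the set of permutations that occur in plans, and fix a plan $(u_\sigma,\sigma)$ for each $\sigma\in S$. We apply Proposition~\ref{prop:pebbles}. We can take $N\leq q^{O(\log q)}$ by Theorem~\ref{thm:uniform}\ref{it:unif-upper}, and $\Delta\leq q^{O(\log q)}$ by Theorem~\ref{thm:diam} and~\ref{F:babai}. We get a fair sequence with $h\leq q^{O(\log q)}$ terms. Extend it periodically. The sequence $(g_r)$ then has period $h$ too.

Choose a bijection $\eta_1\colon[q]\to V$, and set $\eta_r=g_r\circ\eta_1$ and $f(i,r)=\eta_r^{-1}(u_{\sigma_r}(i))$. The assignment $f$ has period $h$, and it is feasible by Lemma~\ref{lem:plans}. We have $f(i,r)=j$ exactly when $g_r(\eta_1(j))=u_{\sigma_r}(i)$. By fairness, for each $\sigma$, this happens for a fraction $1/q$ of the weeks $r\in[h]$ with $\sigma_r=\sigma$. Hence $f$ is balanced.
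\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
If $q=1$, the only assignment has period $1$. Let $q\geq2$ and let $f$ be a balanced feasible assignment. By Lemma~\ref{lem:periodic}, it suffices to show that the group of the instance is transitive. Take plans $(u_r,\sigma_r)$ and bijections $\eta_r$ for $f$ as in Lemma~\ref{lem:plans}.

If $U=\varnothing$, then $(u_1,\sigma)$ is a plan for every $\sigma\in\Sym(V)$, and we are done. Otherwise, fix $i\in U$. Every worker $j$ performs $i$ in some week $r$, and then $\sigma_{r-1}\cdots\sigma_1(\eta_1(j))=\eta_r(j)=i$. So every position lies in the orbit of $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $G$ be the group given by Theorem~\ref{thm:uniform}\ref{it:unif-lower}, and let $S$ be a generating set of $G$ with $|S|\leq4$. Its degree $q'$ satisfies $2\leq q'\leq q$. Identify the set $V$ on which it acts with $\Z/q'\Z$ in an arbitrary way.

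We build an instance with $q'$ workers and with the at most $5q$ tasks of $V\cup(V\times S)$. Each task $v\in V$ is the interval $[-\frac14,\frac14)$. The tasks of $V\times S$ are pairwise disjoint subintervals of $[\frac14,\frac34)$. Thus $U=V$. The set $\calS$ consists of the schedules $(T_{v,\sigma},\{\sigma(v)\})$ for $v\in V$ and $\sigma\in S$, where
\[
T_{v,\sigma}=\{v,\,(v,\sigma)\}\cup\{(v+1,\sigma')\colon\sigma'\in S\setminus\{\sigma\}\}\,.
\]
These schedules are non-overlapping.

We claim that the group of this instance is $G$. For each $\sigma\in S$, the sets $T_{v,\sigma}$ with $v\in V$ partition the tasks, so $\sigma$ occurs in a plan. Conversely, let $(u,\tau)$ be a plan. Since $v\in u^{-1}(v)$, there is $\sigma_v\in S$ with $u^{-1}(v)=T_{v,\sigma_v}$ and $\tau(v)=\sigma_v(v)$. The task $(v+1,\sigma_v)$ is not in $u^{-1}(v)$. The only other set $u^{-1}(v')$ that can contain it is $u^{-1}(v+1)$, and this forces $\sigma_{v+1}=\sigma_v$. So all the $\sigma_v$ coincide and $\tau\in S$, which proves the claim.

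By Lemma~\ref{lem:periodic}, the instance has a balanced feasible assignment. Let $f$ be any such assignment with period $h$, and take bijections $\eta_r$ as in Lemma~\ref{lem:plans}. The permutations $g_r=\eta_r\circ\eta_1^{-1}$ belong to $G$. For a worker $j$ and $v\in V$, we have $g_r(\eta_1(j))=v$ exactly when $f(v,r)=j$. Since $f$ is balanced and has period $h$, this happens for exactly $h/q'$ values of $r\in[h]$. Hence $g_1,\ldots,g_h$ is a uniform family for $G$, and $h\geq\Lambda(q)^c$.
\end{proof}

\section{Concluding remarks}

\subsection{A prime number of workers}
Theorem~\ref{thm:lower} provides an instance with at most $q$ workers, and we do not expect it to hold with exactly $q$ workers for every $q$. If $q$ is prime, a transitive group of degree $q$ contains a $q$-cycle, whose powers form a uniform family of size $q$. The proof of Theorem~\ref{thm:upper} then gives a period at most $q^2\Delta$, with $\Delta$ as in Proposition~\ref{prop:pebbles}. This is polynomial in $q$ if the conjectured polynomial bound on the diameter of transitive groups holds. In contrast, the obstruction in Theorem~\ref{thm:lower} is arithmetic, and no progress on diameters can remove it.

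\subsection{Open question}
We have not determined the exact order of magnitude of $\log h^\star(q)$: our two bounds differ by a factor $(\log\log q)^2\log\log\log q$. Is it true that $\log h^\star(q)=o((\log q)^2)$? A proof along the present lines would require improving both Theorem~\ref{thm:diam} and Theorem~\ref{thm:uniform}\ref{it:unif-upper}.

\end{document}
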